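\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Q}{\mathbb Q}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\dbar}{\overline\partial}

\begin{document}

\title[Symplectic monodromy and topological hyperbolicity]{Symplectic monodromy of canonically polarized families and topological hyperbolicity of the base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth family of canonically polarized manifolds of dimension at most three, over an arbitrary quasi-projective base, is isotrivial if its symplectic monodromy is finite. Hence the base of a non-isotrivial family has infinite fundamental group, without any Torelli hypothesis. In every dimension, we prove that a degeneration whose symplectic monodromy has finite order has a log terminal stable limit.
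\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Set up}
By a \emph{family} we mean a smooth projective morphism $\pi:\mathcal X\to B$ onto a connected complex quasi-projective variety, whose fibres are connected $n$-folds with ample canonical bundle. It is \emph{isotrivial} if all its fibres are isomorphic.

One expects the base of a family that varies in moduli to resemble a hyperbolic curve. Wang \cite{Wang} proved that the generalized Weil--Petersson metric is Griffiths-seminegative if the relative cotangent bundle is $(n-1)$-semipositive. The analytic and birational forms of hyperbolicity are known without this hypothesis, see \cite{VZ, TY, CP, BPW}. Much less is known about the topological form. Zuo \cite[Conjecture 8.1.3]{Zuo} and L\"u--Sun--Zuo \cite{LSZ} predict that $\pi_1(B)$ is infinite, and even of exponential growth. This does not follow from Kobayashi hyperbolicity. The evidence in \cite{LSZ} concerns quasi-finite period maps and elliptic surfaces.

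We replace the monodromy on cohomology by a nonlinear one. Give each fibre a K\"ahler form in its canonical class, and let $(X,\omega_X)$ be one fibre. By Moser's theorem, $\pi$ is a fibre bundle with structure group $\Symp(X,\omega_X)$. The K\"ahler forms in a class form a convex set, so this bundle is independent of the choice. We obtain the \emph{symplectic monodromy}
\begin{equation}
\mu:\pi_1(B)\to\pi_0\Symp(X,\omega_X).
\end{equation}

\subsection{Main result}

\begin{theorem}\label{th:main}
Let $\pi:\mathcal X\to B$ be a family with $n\le 3$. If $\mu$ has finite image, then $\pi$ is isotrivial.
\end{theorem}

The base need not be compact, and nothing is assumed about the degenerations at infinity. Controlling them is the main work, and part of it can be done in every dimension. Recall that the \emph{stable limit} of a family over a punctured curve is the central fibre of the relative canonical model of a semistable reduction.

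\begin{theorem}\label{th:klt}
Let $\pi$ be a family over a smooth curve, with $n$ arbitrary. If the symplectic monodromy around a puncture has finite order, then the stable limit at that puncture is irreducible, normal and Kawamata log terminal (klt).
\end{theorem}

\textbf{Remark}: The monodromy on cohomology cannot replace $\mu$ in Theorem \ref{th:klt}, as stable curves of compact type show. For $K$-trivial fibres there is a Hodge-theoretic counterpart, see \cite{KLSV}.

\subsection{Applications}

\begin{corollary}\label{co:large}
Let $\pi:\mathcal X\to B$ be a family with $n\le3$ whose moduli map is quasi-finite. For every non-constant morphism $B'\to B$ from an irreducible quasi-projective variety, the image of $\pi_1(B')\to\pi_1(B)$ is infinite.
\end{corollary}

For example, the complement of a smooth hypersurface in $\mathbb P^m$, $m\ge2$, has finite fundamental group. It therefore carries no non-isotrivial family with $n\le3$, even when it is Kobayashi hyperbolic.

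\begin{corollary}\label{co:mcg}
Let $X$ be a canonically polarized manifold. Assume that $\dim X\le3$ and $X$ is not isolated in its moduli space, or that $X$ is a fibre of a family over a curve with a stable limit that is not klt. Then $\pi_0\Symp(X,\omega_X)$ is infinite.
\end{corollary}

\textbf{Remark A}: Counting sections of Hamiltonian fibrations over $S^2$ is due to Seidel \cite{Sei} and Lalonde--McDuff--Polterovich \cite{LMP}. The operators in Section \ref{ss:op} are McDuff's \cite{McD1}. For fibrations with no singular fibre, the vanishing in Theorem \ref{th:local} is essentially contained in \cite[Theorem 1.3]{McD2}. Pieloch \cite{Pie} found sections of projective morphisms to $\mathbb P^1$ with one singular fibre. Lemma \ref{le:key} is related, but our total space is only symplectic and we need a non-zero Gromov--Witten invariant. The link between indices of monodromy orbits and discrepancies goes back to McLean \cite{McL}. Metrics of Poincar\'e type were used for degenerating families by Tian \cite{Tian}.

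\medskip

\textbf{Remark B}: We obtain only the infiniteness part of the conjecture in \cite{Zuo, LSZ}. We prove nothing about growth, or about fibres whose canonical bundle is merely semiample. We do not know whether Theorem \ref{th:main} holds for $n\ge4$. The dimension enters only in Step 3 of the proof of Theorem \ref{th:local}.

\subsection{List of notations}\ \

\medskip
\textbf{Basic notions:}

1. $f:Y\to C$: a smooth model of a family over a curve;

2. $g:Y\to Y'$: a morphism to a minimal model, with exceptional divisor $E$;

3. $f^*0=\sum m_iD_i$: a singular fibre, $Y_r=\{|f|\le r\}$, $M=\partial Y_r$;

4. $P\to S^2$: a closed symplectic manifold containing $Y_r$;

5. $\iota:X\to P$: the inclusion of a smooth fibre, with dual class $F$.

\medskip
\textbf{Other notations:}

1. $K=2F-c_1(P)$: the relative canonical class, $h=\iota^*K=[\omega_X]$;

2. $H$: the relative canonical class of the minimal model;

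3. $\langle\cdots\rangle_\beta$: genus zero Gromov--Witten invariants, $\pt$: the point class;

4. $*$: the quantum product of $X$, or the fibrewise quantum product of $P$.

\section{Motivation: the case without bubbles}

This section explains the idea and is not used in the proofs. Over a compact curve $C$, the Weil--Petersson area of a family is a positive multiple of $K_{\mathcal X/C}^{n+1}$, see \cite{Sch}. If $\mu$ is trivial, the family is pulled back, as a symplectic bundle, from a bundle $P\to S^2$. So we would like to show that $\int_PK^{n+1}=0$.

Suppose that the fibres of $P$ contain no pseudoholomorphic spheres. Seidel's theorem gives a compact $2n$-dimensional manifold $\mathcal M$ of sections for which the evaluation map $\mathcal M\times S^2\to P$ has non-zero degree. By the index formula, $K$ has degree zero on these sections. Its pull-back therefore comes from $\mathcal M$, and $K^{n+1}=0$.

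When the curve has punctures, $P$ has a singular fibre and two things go wrong. First, Seidel's proof uses the inverse fibration, and a singular fibre has no symplectic inverse. Section \ref{se:key} constructs an inverse near one well chosen point of the fibre, which turns out to be enough. Second, the relevant class is no longer $K$ but the canonical class $H$ of a minimal model, which may be singular. Section \ref{se:formula} deals with this by using cycles that avoid the singularities.

\section{Intersection formula}\label{se:formula}

\subsection{A model of the degeneration}

\begin{lemma}\label{le:model}
Let $\pi$ be a family over a Zariski open subset $C^0$ of a smooth projective curve $C$. After a finite base change, there are projective morphisms $Y\xrightarrow{g}Y'\to C$, with $Y$ and $Y'$ equal to the family over $C^0$, such that:
\begin{enumerate}
\item $Y'$ is terminal, its fibres are reduced, and $K_{Y'/C}$ is relatively nef. If a fibre of $Y'$ is irreducible, the corresponding stable limit is klt.
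\item $Y$ is smooth, and its fibres have simple normal crossing support. The map $g$ is an isomorphism outside a closed set $Z\subset Y'$ with $\dim Z\le n-2$, and $E=g^{-1}(Z)$ is a divisor.
\item Each of $Y,Y'$ has a relatively ample $\Q$-divisor that is the sum of its relative canonical divisor and a divisor supported over $C\setminus C^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply semistable reduction to the closure of a relative pluricanonical embedding. This uses base change, normalization and blow-ups over $C\setminus C^0$. So the semistable model $Y_0$ has a relatively ample $\Q$-divisor $L$ that is $\Q$-linearly equivalent to $K_{Y_0/C}$ over $C^0$.

Run the relative minimal model program with scaling of $L$ \cite{BCHM}. It ends with a $\Q$-factorial terminal model $Y_1$ that forms a dlt pair with each fibre. If $L_1$ is the transform of $L$, then $K_{Y_1}+\epsilon L_1$ is relatively nef for $0\le\epsilon\le\epsilon_0$, for some $\epsilon_0>0$. By the base point free theorem, these divisors, for rational $0<\epsilon<\epsilon_0$, define one crepant morphism $Y_1\to Y'$. It contracts the curves in fibres on which $K_{Y_1}$ and $L_1$ both vanish.

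This morphism is small. Indeed, let a curve in a fibre meet the open set where $Y_1\simeq Y_0$. A member of a multiple of $L_1$ meets it without containing it, so $L_1$ is positive on the curve. Hence $Y'$ is terminal and smooth in codimension two, and $Y_1\to Y'$ is an isomorphism over its smooth locus.

The components of a fibre of $Y_1$ are normal, and the fibre has simple normal crossings at the generic points of their intersections. Thus the set $Z$ where $Y'$ is singular, or a fibre fails to have simple normal crossings, has codimension at least three. Take for $g$ a log resolution by blow-ups with centres over $Z$ \cite{BM}. This gives (2) and (3).

Finally, an irreducible fibre forms a plt pair with $Y_1$. Its crepant image in the canonical model is again plt, so the stable limit is normal and klt by adjunction \cite[Chapter 5]{KM}.
\end{proof}

Fix $0\in C\setminus C^0$ and a coordinate $t$ there, and regard $f:Y\to C$ locally as a function. Write $f^*0=\sum m_iD_i$. Near this fibre,
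\begin{equation}
K_{Y/C}=g^*K_{Y'/C}+\sum a_iD_i,
\end{equation}
where $a_i>0$ if $D_i\subset E$. For the other components, $a_i=0$ and $m_i=1$. By (3), for small $r$ the manifold $Y_r=\{|f|\le r\}$ has a K\"ahler form $\Omega$ with
\begin{equation}\label{eq:class}
[\Omega]=K_{Y/C}+\sum b_iD_i .
\end{equation}
Until the end of Section \ref{se:key} we assume:

\medskip
\textbf{A:} \emph{The symplectic monodromy around $0$ is trivial.}
\medskip

Choose a symplectic trivialization $M=\partial Y_r\simeq S^1\times X$. Use it to attach the product of a disc with $X$, giving a closed manifold $P\to S^2$.

On a collar of $M$, both $\Omega$ and $\omega_X$ represent minus the first Chern class of the vertical tangent bundle. So $\Omega=\omega_X+d\lambda$, with $\lambda$ closed on each fibre. Cut off $\lambda$ by a function on the base and add a large area form from $S^2$. This makes $P$ symplectic. The form tames an almost complex structure $J_0$ that is the given one on $Y_r$ and makes the projection holomorphic. Changing $r$, or $\Omega$ within its class, changes $P$ only by a deformation.

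Put $H=K-\sum a_iD_i\in H^2(P,\Q)$. The goal of this section is the following local result.

\begin{theorem}\label{th:local}
Under $\mathbf A$, the fibre of $Y'$ over $0$ is irreducible. If moreover $n=3$, then $\int_PH^4=0$ for every choice of trivialization.
\end{theorem}

\subsection{Operators defined by sections}\label{ss:op}
We use rational genus zero Gromov--Witten theory \cite{FO, HS, Hir} through the following facts.

\smallskip
(G1) The invariants are deformation invariant and satisfy the dimension, unit, divisor and associativity axioms. An invariant vanishes if, for some tame almost complex structure, no stable map meets cycles dual to the insertions.

(G2) If $F\cdot\beta=0$, then
\[
\langle\iota_*v,x,y\rangle^P_\beta=\sum_{\iota_*\beta'=\beta}\langle v,\iota^*x,\iota^*y\rangle^X_{\beta'},
\]
see \cite[Proposition 1.6]{McD1}.

(G3) Suppose that a fibration over $S^2$ is a product over an annulus. Pinch the annulus, obtaining two fibrations that meet in $X$. The virtual number of sections is the sum, over the splittings of area and Chern number, of the intersection numbers in $X$ of the virtual cycles of sections of the two pieces \cite[\S2]{McD1}.
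\smallskip

In \cite{McD1} all fibres are smooth, but (G2) and (G3) use this only near the fibre or annulus concerned. Virtual cycles depend only on a neighbourhood of the images of the curves. In Section \ref{se:key} we use them in a non-compact target, after proving that the moduli spaces are compact.

Let $\Lambda$ be the Novikov ring of series $\sum c_\beta q^\beta$, where $c_\beta\in\Q$ and $\beta\in H_2(P,\mathbb Z)/\text{torsion}$, with finitely many terms below each level of area. It is an integral domain. A class $D\in H^2(P)$ defines a derivation $\partial_Dq^\beta=(D\cdot\beta)q^\beta$. From now on cohomology has even degree and coefficients in $\Lambda$.

Every $J_0$-holomorphic sphere has $F$-degree at least zero. Expand the quantum product of $P$ by $F$-degree as $*+\circ+\cdots$. Then $*$ is commutative and associative, and $F*x=\iota_*\iota^*x$. By (G2),
\begin{equation}\label{eq:module}
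\iota^*(x*y)=\iota^*x*\iota^*y,\qquad x*\iota_*v=\iota_*(\iota^*x*v).
\end{equation}
Define $\Lambda$-linear operators and a class $\psi$ by
\[
\Psi(v)=F\circ\iota_*v,\qquad S_x(v)=\iota^*(x\circ\iota_*v),\qquad \psi=\Psi(1).
\]
The quantum multiplications by $x$ and by $F$ commute. Apply them to $\iota_*v$ and take the part of $F$-degree one. Since $F*\iota_*v=0$, we get
\begin{equation}\label{eq:basic}
x*\Psi(v)=\Psi(\iota^*x*v)+\iota_*S_x(v).
\end{equation}
With $v=1$, equations \eqref{eq:module} and \eqref{eq:basic} give
\begin{gather}
S_F(\iota^*x)=\iota^*x*\iota^*\psi,\label{eq:seidel}\\
x*x*\psi=0\quad\text{if }\iota^*x=0.\label{eq:square}
\end{gather}
By the divisor axiom,
\begin{equation}\label{eq:div}
S_D(v)=\partial_D\big(S_F(v)\big),\qquad D\in H^2(P,\Q),\ v\in H^*(X,\Q).
\end{equation}
The component of $\psi$ in degree zero is
\[
\psi_0=\sum_{F\cdot\sigma=1}\langle\pt\rangle_\sigma\, q^\sigma .
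\]
We postpone the proof of the next lemma to Section \ref{se:key}.

\begin{lemma}\label{le:key}
$\psi_0\ne0$.
\end{lemma}

\subsection{Cycles that avoid the singularities}
For $k=0,2,4$, let $I_k$ be the $\Lambda$-span of the classes dual to cycles of real dimension $k$ in $P\setminus E$. Equivalently, $I_k$ consists of the classes of degree $2n+2-k$ that vanish on $E$. Put $I=I_0+I_2+I_4$.

\begin{lemma}\label{le:small}
Let $\gamma\in I_k$ and $x\in H^*(P)$. If $k\le2$, then $x*\gamma=x\cup\gamma$. If $k=4$, then $x*\gamma-x\cup\gamma\in I_0+I_2$ and $H*\gamma=H\cup\gamma$.
\end{lemma}

\begin{proof}
We may assume that $\gamma$ is represented by a map from a closed oriented $k$-manifold to $P\setminus E$. Fix $\beta\ne0$ with $F\cdot\beta=0$. A $J_0$-sphere of $F$-degree zero lies in a fibre, so it has non-negative $H$-degree. By Gromov compactness, for $J$ close to $J_0$, every component of a $J$-stable map of class $\beta$ has $F$-degree zero and non-negative $H$-degree.

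Choose $J$ generic among those that agree with $J_0$ along $E$. The usual transversality results \cite[Chapters 3 and 6]{MS} then hold for simple spheres not contained in $E$. Let $u$ be such a sphere, underlying a component of a stable map of class $\beta$. By positivity of intersections,
\[
-c_1(P)\cdot u=K\cdot u=H\cdot u+\sum a_i\,D_i\cdot u\ge0 ,
\]
with equality only if $H\cdot u=0$ and $u$ avoids $E$.

The space of these spheres with a marked point on $\gamma$ has dimension $k-4-2K\cdot u$. It is therefore empty unless $k=4$ and $K\cdot u=0$. In that case $u$ is isolated and avoids $E$. A second simple sphere $u'$ meeting $u$ is then not contained in $E$, and such pairs form a space of dimension $-2-2K\cdot u'<0$. So every stable map of class $\beta$ that meets $\gamma$ has the image of a single such $u$.

Thus the coefficient of $q^\beta$ in $x*\gamma$ vanishes unless $k=4$ and $K\cdot\beta=H\cdot\beta=0$. In that case it pairs to zero with every cycle in $E$. For homogeneous $x$, it is therefore dual to a cycle in $P\setminus E$ of dimension $4-\deg x$. It vanishes for $x=1$ by the unit axiom and for $x=H$ by the divisor axiom.
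\end{proof}

In particular $I$ is an ideal for $*$, and $\psi*\gamma$ is $\psi_0\gamma$ plus terms of smaller dimension. Lemma \ref{le:key} then gives
\begin{equation}\label{eq:inj}
\gamma\in I,\quad \gamma*\psi=0\quad\Longrightarrow\quad\gamma=0 .
\end{equation}

\subsection{The canonical class of the minimal model}\ \

\medskip
\textbf{Proof of Theorem \ref{th:local}}: Put $V=\int_Xh^n>0$.

\emph{Step 1: irreducibility.} By Lemma \ref{le:model}(3), there is a class $A=K+\sum c_iD_i$ on $P$ whose restriction to $Y_r$ is the pull-back of a relatively ample class on $Y'$. Since $\dim Z<n$, we have $A^n\in I_2$. Equations \eqref{eq:basic} and \eqref{eq:div} give
\[
D_i*\psi=\iota_*\partial_{D_i}(\iota^*\psi).
\]
Multiply by $A^n$ and apply Lemma \ref{le:small}. We get $(A^n\cdot D_i)\psi_0=V\partial_{D_i}\psi_0$. Hence every class $\sigma$ occurring in $\psi_0$ satisfies
\begin{equation}\label{eq:formula}
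D_i\cdot\sigma=\frac{A^n\cdot D_i}{V}.
\end{equation}
Such a class exists by Lemma \ref{le:key}. The left side is an integer, and $\sum m_iD_i\cdot\sigma=1$. The right side is zero if $D_i\subset E$ and positive otherwise. So exactly one component is not contained in $E$, which is the first assertion.

\emph{Step 2: a quantum relation.} For the classes $\sigma$ above, the dimension axiom gives $K\cdot\sigma=0$. By \eqref{eq:formula}, also $H\cdot\sigma=0$. Thus $\partial_H\psi_0=0$.

Holomorphic spheres in $X$ have negative Chern number, so quantum corrections in $X$ strictly raise the degree. In particular $h^{*(n+1)}=0$. By \eqref{eq:seidel}, on the image of $\iota^*$ the operator $S_F$ is $\psi_0$ plus an operator that strictly raises the degree. By \eqref{eq:div}, $S_H$ then strictly raises the degree on this image. Iterating \eqref{eq:basic}, we obtain
\begin{equation}\label{eq:nil}
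H^{*(n+1)}*\psi=\Psi(h^{*(n+1)})+\sum_{j=0}^n\iota_*\big(h^{*(n-j)}*S_H(h^{*j})\big)=0 ,
\end{equation}
because each class in the sum has degree greater than $2n$ on $X$.

\emph{Step 3: the case $n=3$.} Now $\dim Z\le1$, so $H^2\in I_4$. Put
\[
\rho=\int_PH^4,\qquad \eta=H*H-H^2 .
\]
The class $\iota^*\eta=h*h-h^2$ has degree at least six, and its integral vanishes by the unit axiom. So $\iota^*\eta=0$. Lemma \ref{le:small} gives $H*H*H^2=\rho\,\pt$, and therefore
\[
H^{*4}=2\rho\,\pt-H^2*H^2+\eta*\eta .
\]
Multiply by $\psi$. By \eqref{eq:nil} and \eqref{eq:square},
\[
(2\rho\,\pt-H^2*H^2)*\psi=0 .
\]
The first factor lies in $I$, so it vanishes by \eqref{eq:inj}. Its integral is $2\rho-\rho$. Hence $\rho=0$. \qed

\section{Existence of sections}\label{se:key}

In this section we prove Lemma \ref{le:key}, for arbitrary $n$. Number the components so that $m_1=1$ and $b_1\ge b_i$ whenever $m_i=1$. The class $\sum m_iD_i$ vanishes on $Y_r$, so we may subtract a multiple of it in \eqref{eq:class} and assume
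\begin{equation}\label{eq:b}
b_1=0,\qquad b_i\le0\ \text{ whenever } m_i=1 .
\end{equation}

\subsection{A metric with slow monodromy}
Fix a point $p\in D_1$ on no other component, and a K\"ahler form $\omega$ in the class \eqref{eq:class}. After modifying a local potential, there are coordinates $(t,w)$ centred at $p$, with $t=f$ and $|w|<3$, in which $\omega$ is a product of constant multiples of the Euclidean forms.

Choose Hermitian metrics on the bundles $\mathcal O(D_i)$. Let $l_i$ be minus the logarithm of the squared norm of the canonical section. We arrange that $l_i\ge1$, and that $l_i$ depends only on $|t|$ in the chart at $p$.

Put $\ell=-\log r^2$. Let $\varphi$ be smooth, concave and non-decreasing, equal to $\log l$ for $l\le2\ell$, and constant for large $l$. For a small $\epsilon>0$ independent of $r$, the form
\[
\Omega=\omega-\epsilon\sum \sqrt{-1}\,\partial\dbar\varphi(l_i)
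\]
is K\"ahler on $Y_r$ and has the class \eqref{eq:class}. In the chart at $p$ it is a product, with unchanged $w$-part. Near $M$ we have $\varphi(l_i)=\log l_i$.

Write $t=re^{s+\sqrt{-1}\theta}$. Let $R$ be the $\Omega$-horizontal lift of $\partial/\partial\theta$ to $M$. By an \emph{orbit} we mean a closed flow line of period $2\pi$.

\begin{lemma}\label{le:orbit}
For large $\ell$, every orbit $x$ of $R$ bounds a disc $\mathbb D_x$ in $Y_r$ such that:
\begin{enumerate}
\item $\int_{\mathbb D_x}\Omega=O(1/\ell)$.
\item $\mathbb D_x$ has intersection number one with a component $D_i$ of multiplicity one, and zero with the others.
\item Along $x$, the vertical tangent bundle has a unitary frame in which the linearized flow is $1+O(1/\ell)$. The determinant of this frame extends over $\mathbb D_x$ to a nowhere zero section of the dual of $K_{Y/C}+\sum D_j-f^*0$.
\end{enumerate}
\end{lemma}

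\begin{proof}
Cover the central fibre by finitely many small polydiscs in which $f=\prod_{i\in N} z_i^{m_i}$. Put $\lambda_i=-\log|z_i|^2$ and use the frame
\[
e_i=\lambda_iz_i\,\partial/\partial z_i\quad(i\in N),\qquad e_j=\partial/\partial z_j\quad(j\notin N).
\]
Call a function \emph{bounded} if it and each of its derivatives along the $e_a,\bar e_a$ are bounded near $M$, uniformly in $r$. We have
\[
-\partial\dbar\log l_i=l_i^{-2}\partial l_i\wedge\dbar l_i-l_i^{-1}\partial\dbar l_i ,
\]
and $l_i-\lambda_i$ is smooth for $i\in N$. It follows that the matrix of $\Omega$ in this frame and its inverse are bounded. In both matrices, the off-diagonal entries in a row $i\in N$ are $O(1/\lambda_i)$. The brackets of the frame and the functions $\lambda_i/\ell$ are bounded as well.

On $M$ we have $d\log f(e_i)=m_i\lambda_i$ and $\sum m_i\lambda_i=\ell$. So $|d\log f|$ is comparable to $\ell$. The horizontal lift of $t\,\partial/\partial t$ is the metric dual of $d\log f$, divided by $|d\log f|^2$. Hence $\ell R$ has bounded coefficients.

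It follows that $x$ has length $O(1/\ell)$ and stays in one polydisc, and that its linearized flow is $1+O(1/\ell)$ in the frame $e_a$. Let $\mathbb D_x$ be the cone over $x$ in the polydisc. There $\Omega$ has a primitive that is bounded on the $e_a$ near $M$. This gives (1).

The metric and the vertical subspace are constant along $x$ up to $O(1/\ell)$, in the frame $e_a$. We can therefore choose a vertical unitary frame with almost constant coefficients. The $e_a$ are positive multiples of a frame of the logarithmic tangent bundle, which gives (3).

Finally, for $i\in N$,
\[
R(\arg z_i)=\frac{\operatorname{Re}\langle d\log z_i,d\log f\rangle}{|d\log f|^2}\ge-\frac{\text{const}}{\ell},
\]
since the diagonal term in the numerator is positive and the others are $O(\ell)$. So the winding numbers $k_i=D_i\cdot\mathbb D_x$ are non-negative. They satisfy $\sum m_ik_i=1$, which gives (2).
\end{proof}

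\subsection{An inverse near one point}
We attach a flat cylinder to $Y_r$. Radial parallel transport identifies a collar of $M$ with $(-c,0]\times M$. There
\[
\Omega=\Omega|_M+d(\kappa\,d\theta),\qquad \kappa|_{s=0}=0,\qquad\partial_s\kappa>0 .
\]
Reparametrize $\kappa$ in $s$ so that it remains non-decreasing and vanishes near $s=0$. The resulting form extends by $\Omega|_M$ to a closed form $\widehat\Omega$ on
\[
\widehat Y=Y_r\cup\big([0,\infty)\times M\big)\longrightarrow\mathbb C ,
\]
which is non-negative on horizontal planes. The chart at $p$ extends to a product $\mathbb C\times\{|w|<3\}$. For large $T$ put
\[
W_T=\big(\widehat Y\text{ over }\{s<T\}\big)\cup\big(S^2\times\{|w|<1\}\big).
\]
This open manifold maps to $S^2$. It contains the section $\sigma_0=S^2\times\{0\}$ and the point $p_\infty=(\infty,0)$.

Choose a $C^2$-small function $G$ on $M$, equal to $\delta|w|^2$ on $\{|w|\le2\}$ with $\delta>0$, such that the horizontal flow of $\Omega|_M+d(G\,d\theta)$ has only non-degenerate orbits. Lemma \ref{le:orbit} remains true for them. Let $\chi(s)$ rise from $0$ to $1$ on $[3,4]$ and fall back to $0$ on $[T-2,T-1]$. Put
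\[
\Omega_T=\widehat\Omega+d(\chi G\,d\theta)+\tau ,
\]
where $\tau$ is an area form on $S^2$ of total mass $1/\ell$.

Choose an almost complex structure $J$ that makes the projection holomorphic, preserves the horizontal spaces and is compatible with the fibre forms. We take it to be the given one near the central fibre. We take its vertical part standard on $\{|w|\le2\}$ and independent of $s$ for $s\ge0$.

After translating $s$ by $-T$, the closures of the ends of the $W_T$ lie in one fixed manifold $\mathcal C$. It has full fibres over $-\infty<s<1$ and fibres $\{|w|<2\}$ over $1\le s\le\infty$. We perturb $J$ generically on $\mathcal C\setminus\{|w|\le2\}$, keeping the projection holomorphic, by a perturbation that decays exponentially as $s\to-\infty$. We use the same perturbation on $W_T$, cut off near $s=T/2$. If $G$ and the perturbation are small enough, then for every large $T$ we can choose $\tau$ so that $\Omega_T$ tames $J$. The order of choices is $\ell$, $G$, the perturbation, and finally $T$.

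\begin{lemma}\label{le:hbar}
There is $\hbar>0$, depending only on the chart at $p$, with the following property. Every $J$-holomorphic section $u\ne\sigma_0$ of $W_T$, or of $\mathcal C$ with finite area, that passes through $p_\infty$ leaves $\{|w|\le2\}$ and has area at least $\hbar$.
\end{lemma}

\begin{proof}
On $\{|w|\le2\}$, the form $\Omega_T$ is the sum of a non-negative form from the base and
\[
c_0\,d(|w|^2\vartheta),\qquad
\vartheta=\frac{\operatorname{Im}(\bar w\cdot dw)}{|w|^2}+\delta'\chi\,d\theta,\qquad\delta'=\delta/c_0 .
\]
Here $c_0>0$ depends only on the chart. A section $w$ is $J$-holomorphic exactly when $\widetilde w=e^{-\delta'\int\chi\,ds}w$ is holomorphic. Since $\delta'$ is small, $\widetilde w$ has a removable singularity at the end of $\mathcal C$ if $w$ is bounded there. So a section that stays in $\{|w|\le2\}$ and vanishes at $\infty$ is zero.

Otherwise, let $U$ be the part of the domain where $|w|\le a$, for a regular value $a\in(1/2,1)$. A section of $\mathcal C$ of finite area converges to an orbit \cite{Sal}, and the only orbit in $\{|w|\le 2\}$ is $w=0$. So either $U$ is compact, or $w\to0$ at its end. As $\widetilde w(\infty)=0$, the Poincar\'e--Lelong formula gives $\int_{\partial U}\vartheta\ge2\pi-O(\delta')\ge\pi$. By Stokes' theorem, the area of $u(U)$ is at least $c_0\pi/4$.
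\end{proof}

The class $[\Omega_T]-K-\sum b_iD_i$ vanishes on the complement of the fibre over $\infty$, so it is a multiple of $F$. Evaluating on $\sigma_0$ and using $b_1=0$, we find
\begin{equation}\label{eq:classW}
[\Omega_T]=K+\sum b_iD_i+\Big(\int_{\sigma_0}\Omega_T\Big)F,\qquad\int_{\sigma_0}\Omega_T=O(1/\ell).
\end{equation}
We take $\ell$ so large that the errors $O(1/\ell)$ below are less than $\hbar$.

\begin{lemma}\label{le:cap}
The only $J$-holomorphic section of $\mathcal C$ of finite area through $p_\infty$ is $\sigma_0$. No non-constant $J$-sphere in a fibre of $\mathcal C$ meets $\sigma_0$.
\end{lemma}

\begin{proof}
A sphere in a fibre enters the region where $J$ is generic, and has $c_1<0$. Simple spheres with a marked point on $\sigma_0$ form a space of dimension $2c_1-2<0$. This proves the second assertion.

Let $u\ne\sigma_0$ be a section as in the first assertion, asymptotic to the orbit $x$. By Lemma \ref{le:hbar}, it enters the region where $J$ is generic, so it is regular. Close it up with $\mathbb D_x$ to get a class $\beta$ in $W_T$, slightly enlarged if necessary. Then $F\cdot\beta=1$ and $D_j\cdot\beta=\delta_{ij}$ for some $i$ with $m_i=1$.

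In the frame of Lemma \ref{le:orbit}(3), the relative Chern number of the vertical tangent bundle along $u$ is
\[
-\Big(K+\sum D_j-F\Big)\cdot\beta=-K\cdot\beta .
\]
The linearized flow stays close to the identity, so its Conley--Zehnder index $\nu$ satisfies $|\nu|\le n$. The index formula \cite{Sal}, with the point constraint, gives
\[
0\le (n\pm\nu)-2K\cdot\beta-2n\le-2K\cdot\beta .
\]
Now use \eqref{eq:classW}, \eqref{eq:b} and Lemma \ref{le:orbit}(1). The area of $u$ is
\[
K\cdot\beta+b_i+O(1/\ell)<\hbar ,
\]
which contradicts Lemma \ref{le:hbar}.
\end{proof}

\begin{lemma}\label{le:compact}
Fix an area bound, and let $T$ be large. Consider a $J$-curve in $W_T$ over $\{s\ge3\}$ that satisfies the bound and consists of a section through $p_\infty$ with trees of vertical spheres attached. Its part over $\{s\ge T-1\}$ lies in $\{|w|<1/2\}$.
\end{lemma}

\begin{proof}
Take a sequence of such curves with $T\to\infty$, and translate them by $-T$. Over each compact part of the base they lie in a fixed compact subset of $\mathcal C$. By Gromov compactness, a subsequence converges to a section of finite area with trees of vertical spheres attached. There are no spheres near $\infty$, so this section passes through $p_\infty$. By Lemma \ref{le:cap}, it is $\sigma_0$ and no spheres are attached. Hence the curves converge uniformly to $\sigma_0$ over $\{s\ge-1\}$.
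\end{proof}

\subsection{Counting sections}\ \

\medskip
\textbf{Proof of Lemma \ref{le:key}}: Count the stable maps to $W_T$ through $p_\infty$, of degree one over $S^2$, with the same area and Chern number as $\sigma_0$. This area is less than $\hbar$. By Lemma \ref{le:hbar}, the section component is $\sigma_0$, and no area is left for bubbles. The normal bundle of $\sigma_0$ is holomorphically trivial. So $\sigma_0$ is regular and the count is $1$.

We now use $\mathbf A$. Over the annulus $1\le s\le2$, the chosen trivialization gives $\widehat\Omega=\omega_X+d\lambda$. Add a large area form supported in $0<s<3$. By cutting off $\lambda$, deform the symplectic form and $J$ to products over a smaller annulus. Then pinch this annulus. One of the two resulting pieces is $P$, up to deformation. Call the other $W'$. It has no critical points and contains $p_\infty$.

This deformation changes nothing over $\{s\ge3\}$, and the areas of the curves that we count stay bounded independently of $T$. Fix $T$ as in Lemma \ref{le:compact}. Then all these curves stay in a compact set, so the moduli spaces are compact throughout the deformation, including its nodal end. By deformation invariance and (G3),
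\begin{equation}\label{eq:glue}
1=\sum_{\sigma,\sigma'}c_\sigma\cdot c'_{\sigma'} .
\end{equation}
Here $c_\sigma\in H_*(X,\Q)$ is the virtual cycle swept out in the common fibre by the sections of $P$ of class $\sigma$. The cycle $c'_{\sigma'}$ is swept out by the sections of $W'$ of class $\sigma'$ through $p_\infty$.

We claim that each $c'_{\sigma'}$ is a multiple of the class of a point. Let $v\in H^*(X,\Q)$ have positive degree. Its value on $c'_{\sigma'}$ counts sections through $p_\infty$ that meet a cycle dual to $v$ in one fibre. Move this cycle to a fibre over $s=T-1/2$. Having positive codimension there, it can be pushed off the ball $\{|w|\le1/2\}$. By Lemma \ref{le:compact}, no curve meets it. This proves the claim.

Thus the right side of \eqref{eq:glue} is a linear combination of the invariants $\langle\pt\rangle_\sigma$ of $P$ with $F\cdot\sigma=1$. One of them is non-zero. \qed

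\section{Area of the Weil--Petersson metric}

We now deduce the results of the introduction. The number $K_{Y'/C}^{n+1}$ takes the place of the Weil--Petersson area of Section 2.

\medskip
\textbf{Proof of Theorem \ref{th:klt}}: After a finite base change, the monodromy around the puncture is trivial and Lemma \ref{le:model} applies. By Theorem \ref{th:local}, the fibre of $Y'$ is irreducible. The conclusion follows from Lemma \ref{le:model}(1). \qed

\medskip
\textbf{Proof of Theorem \ref{th:main}}: Suppose that $\pi$ is not isotrivial. Restrict it to a curve on which the moduli map is non-constant, normalize, and pass to a finite cover. We get a non-isotrivial family over $C^0\subset C$ with trivial symplectic monodromy. Multiplying all fibres by a fixed canonically polarized manifold keeps the monodromy trivial and the Kodaira--Spencer map non-zero. So we may assume $n=3$. We may also assume that $C^0\ne C$ and that Lemma \ref{le:model} applies.

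By Viehweg's semipositivity theorem, $K_{Y'/C}$ is nef. By Koll\'ar's theorem for fibres of general type \cite{Kol}, non-isotriviality implies that $f_*\mathcal O(mK_{Y/C})$ is non-zero and ample for some $m$. Hence $m'K_{Y'/C}$ minus a fibre is effective for some $m'>0$. Intersecting with $K_{Y'/C}^3$ gives
\begin{equation}\label{eq:pos}
K_{Y'/C}^4>0 .
\end{equation}

Let $C_1$ be the complement of small discs around the points of $C\setminus C^0$. It retracts onto a graph and the monodromy is trivial, so the family over $C_1$ is trivial as a symplectic bundle. Fix a trivialization. Its restrictions to the boundary circles define closed manifolds $P_1,\dots,P_N$ as in Section \ref{se:formula}.

Over $C_1$, the trivialization identifies the $\Q$-line bundle $g^*K_{Y'/C}$ topologically with the pull-back of $K_X$. Choose a connection on it that is pulled back from $X$ over $C_1$. The fourth power of its curvature vanishes there. The connection extends in the same way over the product attached in each $P_j$, and its first Chern form then represents $H$. By Theorem \ref{th:local},
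\[
K_{Y'/C}^4=\sum_{j=1}^N\int_{P_j}H^4=0 .
\]
This contradicts \eqref{eq:pos}. \qed

\medskip
\textbf{Proof of Corollaries \ref{co:large} and \ref{co:mcg}}: In Corollary \ref{co:large}, the family pulled back to $B'$ is not isotrivial. Its symplectic monodromy is infinite by Theorem \ref{th:main}, and it factors through $\pi_1(B)$.

In the first case of Corollary \ref{co:mcg}, the Hilbert scheme of pluricanonically embedded manifolds provides a non-isotrivial family with $X$ as a fibre, and Theorem \ref{th:main} applies. The second case follows from Theorem \ref{th:klt}. \qed

\end{document}
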